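\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm,fullpage,enumitem,hyperref}
\setlist[enumerate]{leftmargin=2em}
\setlist[itemize]{leftmargin=1.5em}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\nnrm}[1]{{\vert\kern-0.25ex\vert\kern-0.25ex\vert #1\vert\kern-0.25ex\vert\kern-0.25ex\vert}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sfp}{\mathsf p}
\newcommand{\sfr}{\mathsf r}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\diag}{\operatorname{diag}}

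\begin{document}

\title{Complete loss of Sobolev regularity for incompressible Euler equations\\ with data in critical spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $d\ge3$, we show that a generic divergence-free field in the critical space $H^{d/2+1}(\bbR^d)$ is not the initial value of any admissible weak solution of the Euler equations in $L^1_tH^s$, however small $s>0$ and the time interval may be. We also prove norm inflation from $H^{d/2+1}$ to $H^s$ for every $s>0$. The theorems of Bourgain--Li and Kim--Jeong concern the case $s=d/2+1$. Both results extend to the critical Besov spaces $B^{d/2+1}_{2,q}$ with $1<q<\infty$.
\end{abstract}

\section{Introduction}

\subsection{Main results}

We study the motion of an ideal incompressible fluid in $\bbR^d$, $d\ge3$, governed by
\begin{equation}\label{eq:euler}
\left\{
\begin{aligned}
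\rd_t u+u\cdot\nb u+\nb p&=0,\\
\dv u&=0,\\
u(0)&=u_0.
\end{aligned}
\right.
\end{equation}
This problem is locally well-posed in $H^s$ for $s>d/2+1$ (\cite{KL,KP}). At the critical exponent, a solution can leave $H^{d/2+1}$ at once. This was proved by Bourgain--Li \cite{BL1,BL3} for $d=2,3$ and by Kim--Jeong \cite{KJ} for all $d\ge3$. These theorems leave open how much regularity can be lost, and in particular whether \eqref{eq:euler} can be solved in the critical space with some loss of derivatives. We show that all regularity above the energy space can be lost.

An \emph{admissible weak solution} on $[0,\delta]$ is a weakly continuous map $u:[0,\delta]\to L^2(\bbR^d)$ which solves \eqref{eq:euler} in the sense of distributions and satisfies $\nrm{u(t)}_{L^2}\le\nrm{u_0}_{L^2}$ for all $t$.

\begin{theorem}[Nonexistence]\label{thm:nonexist}
Let $d\ge3$. In the space of divergence-free fields in $H^{d/2+1}(\bbR^d)$ there is a dense $G_\delta$ set $\mathcal G$ with the following property. If $u_0\in\mathcal G$, then \emph{no} admissible weak solution of \eqref{eq:euler} belongs to
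\[
L^1([0,\delta];H^s(\bbR^d))
\]
for \emph{any} $\delta>0$ and \emph{any} $s>0$. The set $\mathcal G$ contains $C^\infty$ fields of arbitrarily small $H^{d/2+1}$ norm.
\end{theorem}

The counterpart for smooth solutions reads as follows.

\begin{theorem}[Strong norm inflation]\label{thm:inf}
Let $d\ge3$ and $s,\delta,\varepsilon,A>0$. There is a divergence-free $u_0\in C_c^\infty(\bbR^d)$ with $\nrm{u_0}_{H^{d/2+1}}<\varepsilon$ whose smooth solution exists on an interval $[0,\delta^*]$, $\delta^*<\delta$, and satisfies
\[
\int_0^{\delta^*}\nrm{u(t)}_{H^s(\bbR^d)}\,\ud t>A.
\]
\end{theorem}

The range of parameters is optimal. The energy bound excludes $s=0$, and local well-posedness excludes any larger Sobolev exponent for the data. For $d=2$, conservation of enstrophy keeps the $H^1$ norm bounded. A weak solution in $L^\infty_tH^s$ with $s>(d+2)/6$ conserves energy, by the commutator argument of \cite{CET}. Hence admissibility is automatic in that class, and the two theorems contain Theorems 1.1 and 1.2 of \cite{KJ}. The data of Theorem \ref{thm:nonexist} are assembled from pieces which escape to infinity. We do not obtain nonexistence for compactly supported data, or on the torus.

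Let us compare with the work done since \cite{KJ}. At critical regularity, Bang--Cheskidov \cite{BC} found the sharp range of Lorentz spaces for ill-posedness of the 3D axisymmetric equation, and Shikh Khalil \cite{SK} treated critical Besov spaces in 2D. In these results the norm which grows is a critical one. Loss of derivatives is known for \emph{supercritical} data. C\'ordoba, Mart\'inez-Zoroa and O\.za\'nski \cite{CMO} obtained a gap loss in 2D, and Jeong, Mart\'inez-Zoroa and O\.za\'nski \cite{JMO} obtained a loss which is continuous in time for $u_0\in H^s(\bbR^3)$, $1<s<5/2$. Luo \cite{Luo} proved norm inflation in $H^s(\bbR^3)$, $0<s<5/2$, for data which are small in that same space. Finally, finite-time blow-up from smooth data has recently been obtained in three dimensions \cite{OAI,ABC,SWZ}. Those theorems assert that the velocity gradient becomes unbounded, and we do not use them. To our knowledge, neither Theorem \ref{thm:nonexist} nor Theorem \ref{thm:inf} has been stated before for any $s<d/2+1$.

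\subsection{Axisymmetric Euler with and without swirl}

Two symmetry classes enter the construction. First, write $x=(x_h,x_d)$ and $r=|x_h|$. For a solution $u=u^r(t,r,x_d)e_r+u^d(t,r,x_d)e_d$, the scalar vorticity $\omega=\rd_du^r-\rd_ru^d$ satisfies
\begin{equation}\label{eq:noswirl}
(\rd_t+u\cdot\nb)\frac{\omega}{r^{d-2}}=0 .
\end{equation}
Suppose that $\omega$ is odd in $x_d$, compactly supported, and zero near the origin. Then $u(0)=0$. By symmetry and the identity $\Delta u^d=-\dv_h(\omega x_h/r)$,
\begin{equation}\label{eq:strain}
\nb u(0)=\sigma E,\qquad \sigma=\int_{\bbR^d}\mathcal K\,\frac{\omega}{r^{d-2}}\,\ud x,\qquad \mathcal K(x)=c_d\frac{r^{d-1}x_d}{|x|^{d+2}},
\end{equation}
where $E=\diag(-1,\dots,-1,d-1)$ and $c_d>0$.

Second, write $x=(x',x'')\in\bbR^2\times\bbR^{d-2}$ and $Jx=(-x_2,x_1,0,\dots,0)$. Let $u=U+\Omega Jx$, where the field $U$ commutes with the action of $O(2)$ on $x'$ and the scalar $\Omega$ is invariant under it. Then \eqref{eq:euler} is equivalent to
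\begin{equation}\label{eq:swirl}
(\rd_t+U\cdot\nb)(|x'|^2\Omega)=0,\qquad \rd_tU+U\cdot\nb U+\nb p=\Omega^2(x',0),\qquad \dv U=0.
\end{equation}

The smallness of our data is decided by the part without swirl, which leaves enough room for the following refinement.

\begin{theorem}\label{thm:Besov}
For every $1<q<\infty$, Theorems \ref{thm:nonexist} and \ref{thm:inf} remain true with $H^{d/2+1}$ replaced by $B^{d/2+1}_{2,q}$.
\end{theorem}

For $q=1$ the problem is locally well-posed \cite{Chae}.

\subsection*{Organization of the paper}
In \S\ref{sec:prelim} we describe the data, state the Key Lemma, prove a linear estimate in analytic norms, and outline the argument. In \S\ref{sec:short} we produce a strong strain from small data, and in \S\ref{sec:column} we use it to form an unstable vortex column. The three theorems are deduced in \S\ref{sec:nonexist} and \S\ref{sec:inflation}. The Key Lemma is proved in \S\ref{sec:key}.

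\subsection*{Notation}
We write $(\nb u)_{ij}=\rd_ju_i$ and use the operator norm for matrices. A \emph{smooth solution} is a solution in $C([0,T];H^n)$ for every $n$. We recall from \cite{KL,KP} that it satisfies
\begin{equation}\label{eq:Hn}
\nrm{u(t)}_{H^n}\le\nrm{u(0)}_{H^n}\exp\Big(C_n\int_0^t\nrm{\nb u}_{L^\infty}\Big),
\end{equation}
and can be continued as long as the integral is finite. We put $\Sigma_\delta=\{z\in\mathbb C^d:\max_j|\operatorname{Im}z_j|<\delta\}$. The constants $C$, which may change from line to line, and those implicit in $\lesssim$ and $O(\cdot)$ never depend on the large parameters $N$, $K$, $k$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Choice of initial data}

Fix $1<q\le2$, and let $\cB$ be the space of divergence-free fields in $B^{d/2+1}_{2,q}$. The choice $q=2$ gives $H^{d/2+1}$. For a large integer $N$, set
\begin{equation}\label{eq:param}
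\eta=\tfrac13\big(1-\tfrac1q\big),\quad \epsilon=N^{2\eta-1},\quad L=e^N,\quad K=e^{N^3},\quad \lambda=N^{13},\quad \mu_*=N^{4d},\quad \nu=N^5\mu_*^{-2}.
\end{equation}
Note that $\epsilon N\le N^{1/3}$. Up to a frequency cutoff and a rescaling, the data have three parts.

The first is a family of vortex rings without swirl. Fix an odd smooth function $f\not\equiv0$, supported in $[-2,-1]\cup[1,2]$, with $0\le f\le1$ on $[1,2]$. For a constant $\ell\ge1$, to be chosen independently of $N$, take $\chi\in C_c^\infty((-2,\ell+2);[0,1])$ equal to $1$ on $[-1,\ell+1]$. The scalar vorticity of the rings is
\begin{equation}\label{eq:data}
\omega_0(x)=\epsilon\sum_{j=1}^N\phi(L^jx),\qquad \phi(x)=r^{d-2}f(r^{d-1}x_d)\,\chi(\log r).
\end{equation}
The second part is a weak, elongated swirl $\nu S_0(x',x''/\lambda)$, where
\begin{equation}\label{eq:S0}
S_0(a)=e^{-|a'|^4-|a''|^2}Ja .
\end{equation}
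The third is a tiny wave packet, supplied by the next lemma.

\subsection{The Key Lemma}

In the rest of this section and in \S\ref{sec:key}, $K$ is any number which is large in terms of $d$, and all constants depend only on $d$.

\begin{lemma}\label{lem:key}
Let $u$ be a smooth solution on $[0,T]$, where $K^{-1}\le T\le1$. Let $X(t,a)$ be its flow, and put $F=\nb X$ and $B=(\rd_tF)F^{-1}=\nb u\circ X$. Assume the following.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $F$, $F^{-1}$ and $\rd_tF$ extend holomorphically to $a\in\Sigma_{1/K}$, and are bounded there by $K$.
\item For a continuous function $\gamma\ge0$,
\begin{equation}\label{eq:gamma}
-B(t,a)\xi\cdot\xi\le\gamma(t)|\xi|^2\qquad(a,\xi\in\bbR^d).
\end{equation}
We put $W(t)=\exp\int_0^t\gamma$.
\item For some $a_*$, the matrices $B(t,a_*)$ preserve both $e_d^\perp$ and $\bbR e_d$, and the equation $\dot b=-B(t,a_*)b$ has a solution $b(t)\in e_d^\perp$ with $|b(0)|=1$ and $|b(T)|\ge W(T)/K$.
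\end{enumerate}
Then for every $k\ge K^C$ there is a smooth solution $\tilde u$ on $[0,T]$ such that
\begin{equation}\label{eq:key}
\nrm{\tilde u(0)-u(0)}_{H^{d+2}}\le \frac{K^Ck^{d+2}}{W(T)},\qquad \int_0^T\nrm{\tilde u(t)}_{H^s}\,\ud t\ge K^{-C}k^s\quad(0\le s\le1).
\end{equation}
\end{lemma}

Here $W$ is the growth allowed by the energy estimate for the linearized equations, and (iii) says that short waves nearly attain it. The point of the lemma is that such a wave can be followed, in the nonlinear equation, up to an amplitude $K^{-C}$ which is \emph{independent of its frequency} $k$.

\subsection{Analytic norms}

Let $\mathbb M=\bbR^d\times(\bbR/2\pi\mathbb Z)$, with coordinates $(a,\theta)$. Functions of $a$ are regarded as functions on $\mathbb M$. The symbol $\rd$ stands for the $d+1$ partial derivatives, and $\nb$ for those in $a$. For $1\le\rho\le2$, define
\[
\nnrm f_\rho=\sum_\alpha\frac{\rho^{|\alpha|}}{\alpha!}\sum_{|\beta|\le d+2}\nrm{\rd^{\alpha+\beta}f}_{L^2(\mathbb M)},\qquad
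\nnrm{\rd f}_\rho=\sum_i\nnrm{\rd_if}_\rho=\frac{\ud}{\ud\rho}\nnrm f_\rho .
\]
If $\nnrm f_1<\infty$, then $f$ and $\rd f$ extend holomorphically to $a\in\Sigma_1$, with the bound $C\nnrm f_1$. The Leibniz rule and the inequality $\nrm{fg}_{H^{d+2}}\lesssim\nrm f_{H^{d+1}}\nrm g_{H^{d+2}}+\nrm f_{H^{d+2}}\nrm g_{H^{d+1}}$ give
\[
\nnrm{fg}_\rho\lesssim\nnrm f_\rho\nnrm g_\rho,\qquad
\nnrm{\rd_if\,\rd_jg}_\rho\lesssim\nnrm f_\rho\nnrm{\rd g}_\rho+\nnrm{\rd f}_\rho\nnrm g_\rho .
\]
For $T\le1$ and a positive weight $W(t)$, let $\rho(t)=2-t$ and
\[
\nrm f_{\cY(W)}=\int_0^T\frac{\nnrm{f(t)}_{\rho(t)}}{W(t)}\,\ud t,\qquad
\nrm f_{\cX(W)}=\sup_{0\le t\le T}\frac{\nnrm{f(t)}_{\rho(t)}}{W(t)}+\nrm{\rd f}_{\cY(W)} .
\]
Elements of $\cX(W)$ are taken continuous in time with values in every $H^n$. We obtain
\begin{equation}\label{eq:prod}
\begin{aligned}
\nrm{fg}_{\cX(W)}+\nrm{f\,\rd g}_{\cY(W)}+\nrm{\rd f\,\rd g}_{\cY(W)}&\lesssim\nrm f_{\cX(1)}\nrm g_{\cX(W)},\\
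\nrm{fg}_{\cY(W)}&\lesssim\nrm f_{\cX(1)}\nrm g_{\cY(W)} .
\end{aligned}
\end{equation}
Since $\frac{\ud}{\ud t}\nnrm f_{\rho(t)}+\nnrm{\rd f}_{\rho(t)}\le\nnrm{\rd_tf}_{\rho(t)}$, integration in time gains one derivative:
\begin{equation}\label{eq:gain}
\nrm f_{\cX(1)}\lesssim\nnrm{f(0)}_2+\nrm{\rd_tf}_{\cY(1)} .
\end{equation}

Call a coefficient $c\in C([0,T];L^\infty(\bbR^d))$ \emph{slow} if it extends holomorphically to $a\in\Sigma_{K^{10}}$ and is bounded there by $K$. Then $|\nb^\alpha c|\le\alpha!\,K^{1-10|\alpha|}$ on $\bbR^d$, so the Leibniz rule gives
\begin{equation}\label{eq:slow}
\begin{gathered}
\sum_\alpha\frac{\rho^{|\alpha|}}{\alpha!}\sum_{|\beta|\le d+2}\nrm{[\rd^{\alpha+\beta},c]f}_{L^2}+\nnrm{(\nb c)f}_\rho\lesssim K^{-9}\nnrm f_\rho,\\
\nnrm{cf}_\rho\le(\nrm c_{L^\infty(\bbR^d)}+CK^{-9})\nnrm f_\rho .
\end{gathered}
\end{equation}
For a product of two slow coefficients the same holds with $K^{-8}$.

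For $k\ge0$, put $\cD=\nb+ke_d\rd_\theta$. Let $\bbP$ be the orthogonal projection of $L^2(\mathbb M;\bbR^d)$ onto the fields with $\cD\cdot v=0$. It is a Fourier multiplier, and $\bbP\sfp=0$ implies $\cD_i\sfp_j=\cD_j\sfp_i$.

\begin{lemma}[Linear estimate]\label{lem:linear}
Let $F,F^{-1},\rd_tF$ be slow, let $B=(\rd_tF)F^{-1}$ satisfy \eqref{eq:gamma}, and let $W=\exp\int_0^t\gamma$. Given $h\in\cY(W)$ and $V(0)$ with $\nnrm{V(0)}_2<\infty$ and $\cD\cdot(F^{-1}V)(0)=0$, the problem
\begin{equation}\label{eq:linear}
\rd_tV+BV+F^{-T}\sfp=h,\qquad \cD\cdot(F^{-1}V)=0,\qquad \bbP\sfp=0
\end{equation}
has a unique solution. Uniformly in $k$,
\[
\nrm V_{\cX(W)}+K^{-C}\big(\nrm{\rd_tV}_{\cY(W)}+\nrm{\sfp}_{\cY(W)}\big)\lesssim\nnrm{V(0)}_2+\nrm h_{\cY(W)} .
\]
\end{lemma}

\begin{proof}
With $v=F^{-1}V$ and $g=F^TF\ge K^{-2}$, the problem becomes
\begin{equation}\label{eq:linear2}
g\,\rd_tv+2F^T(\rd_tF)v+\sfp=F^Th,\qquad \bbP v=v,\qquad\bbP\sfp=0 .
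\end{equation}
The operator $\bbP g$ is invertible on $\bbP L^2$ and, by difference quotients, on every $\bbP H^n$. So \eqref{eq:linear2} is a linear ODE with bounded coefficients in each of these spaces, and is uniquely solvable. The estimates below are made first for the partial sums over $|\alpha|\le n$. This is possible because commutators contain only lower derivatives.

Apply $\rd^\kappa$, $\kappa=\alpha+\beta$, to \eqref{eq:linear2}. The field $\rd^\kappa\sfp$ is orthogonal to $\rd^\kappa\rd_tv$ and to $\rd^\kappa v$. Testing with the first of these and using \eqref{eq:slow}, we get
\begin{equation}\label{eq:vt}
\nnrm{\rd_tv}_\rho\lesssim K^4\nnrm v_\rho+K^3\nnrm h_\rho .
\end{equation}
Testing with the second, we get
\[
\frac12\frac{\ud}{\ud t}\nrm{F\rd^\kappa v}_{L^2}^2=-\langle BF\rd^\kappa v,F\rd^\kappa v\rangle+\langle\rd^\kappa h+F^{-T}\mathcal C_\kappa,F\rd^\kappa v\rangle,
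\]
where $\mathcal C_\kappa=[\rd^\kappa,F^T]h-[\rd^\kappa,g]\rd_tv-2[\rd^\kappa,F^T\rd_tF]v$. Define $\mathcal E_\rho(v)$ as $\nnrm v_\rho$, but with $\nrm{F\rd^\kappa v}_{L^2}$ in place of $\nrm{\rd^\kappa v}_{L^2}$. By \eqref{eq:slow},
\[
\mathcal E_\rho(v)\simeq\nnrm V_\rho,\qquad \nnrm{\rd V}_\rho\lesssim\mathcal E_\rho(v)+\sum_i\mathcal E_\rho(\rd_iv).
\]
By \eqref{eq:slow} and \eqref{eq:vt}, the weighted sum of the norms $\nrm{F^{-T}\mathcal C_\kappa}_{L^2}$ is $O(K^{-2})(\mathcal E_\rho(v)+\nnrm h_\rho)$. Hence
\[
\frac{\ud}{\ud t}\mathcal E_{\rho(t)}(v)+\sum_i\mathcal E_{\rho(t)}(\rd_iv)\le(\gamma+1)\mathcal E_{\rho(t)}(v)+2\nnrm h_{\rho(t)} .
\]
Dividing by $e^tW(t)$ and integrating gives the bound for $V$. The bounds for $\rd_tV$ and $\sfp$ follow from \eqref{eq:vt} and \eqref{eq:linear2}.
\end{proof}

\subsection{Ideas of the proof}

A critical norm of size one allows a large velocity gradient only if many scales are present, and the smallest of them carries very little energy. To affect $H^s$ for small $s$, we need an instability whose total amplification exceeds every power of the inverse of that scale. We reach it in three steps.

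\begin{itemize}
\item \textit{Strain from rings.} The rings \eqref{eq:data} compress the horizontal directions at the origin by a factor $\mu(t)$. As in \cite{EJ,KJ}, the $j$-th ring contributes about $1/j$ to $\log\mu$ before it is deformed. Our profile is spread along the streamlines of the strain, so it stays effective for longer, and $\mu$ reaches any prescribed power of $N$. Lengthening this time window by a choice of the profile is an idea of Bang--Cheskidov \cite{BC}. Widely separated rings appear in \cite{CMZ}. We use the sign opposite to that in \cite{KJ,BC}, so that the rings themselves are not amplified.

\item \textit{A vortex column.} The compression multiplies the vorticity of the swirl \eqref{eq:S0} by $\mu^2$, up to size $N^5$. The column is so long that it stays laminar, as an estimate in analytic norms shows. It violates Rayleigh's criterion for centrifugal stability \cite{Ray}. The profile $e^{-|a'|^4}$ is chosen so that the short-wave growth rate of \cite{FV,LH} equals the bound given by the energy estimate. We get $\log W(T)\gtrsim N^4$, while all scales and norms are bounded by powers of $K=e^{N^3}$.

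\item \textit{A wave of large amplitude.} We apply the Key Lemma with $k=\exp(N^{7/2})$. The resulting wave has gradient about $K^{-C}k$, far too large for stability estimates in Sobolev spaces. We use analyticity instead, as one does for vortex sheets \cite{SSBF}. The mean flow generated by the wave shifts its phase by a large amount, an effect studied by Cheverry \cite{Chev}. We absorb this shift by working in the Lagrangian coordinates of the unknown mean flow, in the spirit of \cite{AM}. Controlling nonlinear terms by the fastest linear growth is a familiar device in instability proofs \cite{Gre}.
\end{itemize}

\begin{remark}
Amplification of short waves by a parent flow also drives the blow-up constructions \cite{OAI,ABC,SWZ}, and a frequency cutoff of the parent, as in \S\ref{sec:column}, is used in \cite{ABC}. Those papers correct their approximate solutions by a boundary value problem in time. We solve only initial value problems, and need no condition on the pressure Hessian.
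\end{remark}

\section{Short time dynamics}\label{sec:short}

In \S\ref{sec:short} and \S\ref{sec:column} the parameters are those of \eqref{eq:param}, $N$ is large, and constants may depend on $d$, $q$ and $\ell$.

\begin{proposition}\label{prop:rings}
One can fix $\ell=\ell(d,q)$ so that the solution $u^{(1)}$ with initial vorticity \eqref{eq:data} is smooth on $[0,1]$ and has the following properties. Write $\nb u^{(1)}(t,0)=\sigma(t)E$ and $\mu(t)=\exp\int_0^t\sigma$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\nrm{u^{(1)}(0)}_\cB\lesssim N^{-\eta}$, and $\nrm{u^{(1)}(t)}_{H^n}\le e^{C_nN^2}$ for every $n$.
\item $0\le\sigma(t)\lesssim N^{1/3}$, and for every $(t,x)$ there is $\tilde\sigma\in[0,\sigma(t)]$ with $|\nb u^{(1)}(t,x)-\tilde\sigma E|\le1$.
\item There is $T\le N^{-\eta}$ with $\mu(T)=\mu_*$.
\end{enumerate}
\end{proposition}

\begin{proof}
We drop the superscript. The data are $u(0)=\epsilon\sum_jL^{-j}U(L^jx)$, where $U\in\bigcap_nH^n$ has scalar vorticity $\phi$. The $j$-th summand, without the factor $\epsilon$, has norm $CL^{\pm j}$ in $\dot H^{d/2+1\pm1}$. Hence the Littlewood--Paley pieces satisfy
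\[
2^{i(d/2+1)}\nrm{\dot\Delta_iu(0)}_{L^2}\lesssim\epsilon\sum_{j=1}^N\min\{2^iL^{-j},2^{-i}L^j\}.
\]
The right side is $O(\epsilon)$ in $\ell^\infty_i$ and $O(\epsilon N)$ in $\ell^1_i$. Therefore $\nrm{u(0)}_\cB\lesssim\epsilon N^{1/q}=N^{-\eta}$. Also $\nrm{u(0)}_{H^n}\le e^{C_nN^2}$, so the rest of (a) will follow from (b) and \eqref{eq:Hn}.

Let $\Phi$ be the flow. Split $\omega=\sum_j\omega_j$ by transporting each ring according to \eqref{eq:noswirl}. Let $u_j$ be the velocity of $\omega_j$, and write $\nb u_j(t,0)=\sigma_j(t)E$. The half-spaces $\{\pm x_d>0\}$ are invariant, so $\mathcal K\omega_j\ge0$. We have $|\omega_j|/r^{d-2}\le\epsilon L^{j(d-2)}$, and the support of $\omega_j$ has volume at most $C_d\ell L^{-jd}$. Since $|\mathcal K|\le c_d|x|^{-2}$, and $\int_D|x|^{-2}\le C_d|D|^{1-2/d}$ for every measurable set $D$, formula \eqref{eq:strain} gives
\begin{equation}\label{eq:upper}
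0\le\sigma_j(t)\le C_0\ell^{1-2/d}\epsilon,
\end{equation}
with $C_0$ independent of $\ell$. In particular $0\le\sigma\lesssim N^{1/3}$.

\medskip\noindent\textit{Proof of} (b). Suppose that (b) holds up to some time $t\le1$. Then $\nrm{\nb u}_{L^\infty}\lesssim N^{1/3}$. The flow fixes the origin and preserves the axis, and it is bi-Lipschitz with constant $e^{CN^{1/3}}$. Moreover $u^r/r\le1$, because $u^r/r$ is an eigenvalue of $\nb u$ with a horizontal eigenvector. By \eqref{eq:noswirl}, with $R=e^{CN^{1/3}}$,
\[
\operatorname{supp}\omega_j\subset\{R^{-1}\le L^jr,\ L^j|x|\le R\},\qquad |\omega_j|\lesssim\epsilon,\qquad |\nb(\omega_je_r)|\le\epsilon R^CL^j .
\]
The matrix $\nb u_j$ is obtained from $\omega_je_r$ by Calder\'on--Zygmund operators. Splitting the kernel at the radii $R^{-C}L^{-j}$ and $RL^{-j}$, we find $\nrm{\nb u_j}_{L^\infty}\lesssim\epsilon\log R\lesssim N^{-1/3}$. Away from the support, the size of the kernel gives
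\[
|\nb u_j(x)-\sigma_jE|\lesssim RL^{-1/3}\ \text{ if }L^j|x|<L^{-1/3},\qquad
|\nb u_j(x)|\lesssim L^{-1/3}\ \text{ if }L^j|x|>L^{1/3}.
\]
For a given $x$, at most one index $j$ falls under neither case. Thus
\begin{equation}\label{eq:decomp}
\nb u(t,x)=\sum_{i:\,L^i|x|<L^{-1/3}}\sigma_i(t)E+O(N^{-1/3}).
\end{equation}
This improves the bound $1$ in (b) to $1/2$. The same computation applies at $t=0$. By continuity, the solution exists and satisfies (b) and \eqref{eq:decomp} on $[0,1]$.

\medskip\noindent\textit{Proof of} (c). Put $\tau_j(t)=\int_0^t\sum_{i<j}\sigma_i$ and $t_j=\ell^{2/d}/(C_0\epsilon j)$. By \eqref{eq:upper}, $0\le\tau_j(t)\le\ell$ for $t\le\min\{t_j,1\}$. Integrate \eqref{eq:decomp} along the segment from the origin to a point $x\in\operatorname{supp}\omega_j(t)$. On the part within distance $L^{-j-1/3}$ of the origin, use only $\nrm{\nb u}_{L^\infty}\lesssim N^{1/3}$. We obtain
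\[
|u(t,x)-\dot\tau_j(t)Ex|\lesssim N^{-1/3}|x| .
\]
By Gr\"onwall's inequality, $|\Phi(t,x)-e^{\tau_j(t)E}x|\lesssim N^{-1/3}|x|$ for $x\in\operatorname{supp}\omega_j(0)$ and $t\le\min\{t_j,1\}$. The map $e^{\tau E}$ preserves volume and the quantity $r^{d-1}x_d$, and it multiplies $r$ by $e^{-\tau}$. Changing variables in \eqref{eq:strain}, we get for these times
\[
\frac{\sigma_j(t)}\epsilon=\int\mathcal K(x)f(r^{d-1}x_d)\,\chi(\log r+\tau_j(t))\,\ud x+O(N^{-1/3})\ge c_0 .
\]
Here $2c_0=\int_{|\log r|\le1}\mathcal K(x)f(r^{d-1}x_d)\,\ud x>0$ is independent of $\ell$. We have $t_j\le N^{-\eta}$ for $j\ge CN^{1-\eta}$, and hence
\[
\log\mu(N^{-\eta})\ge\sum_{CN^{1-\eta}\le j\le N}c_0\epsilon t_j=\frac{c_0\ell^{2/d}}{C_0}\,\eta\log N+O(1).
\]
It remains to fix $\ell$ with $c_0\eta\ell^{2/d}\ge5dC_0$.
\end{proof}

From now on $T$ is the time in (c). Thus $\mu$ is nondecreasing and $1\le\mu\le\mu_*$ on $[0,T]$. Since $\sigma\le N$, we have $T\ge1/N$.

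\section{Formation of a vortex column}\label{sec:column}

We first replace $u^{(1)}$ by an analytic approximate solution. Let $\mathsf S$ be a smooth radial Fourier cutoff, equal to $1$ for $|\xi|\le K/2$ and to $0$ for $|\xi|\ge K$. By Proposition \ref{prop:rings}(a), $\nrm{(1-\mathsf S)u^{(1)}}_{H^n}=O(K^{-j})$ for all fixed $n$ and $j$. Put
\[
\bar u(t,x)=K^{13}(\mathsf Su^{(1)})(t,K^{-13}x).
\]
This field has the symmetries of $u^{(1)}$, and it satisfies
\begin{equation}\label{eq:ubar}
\begin{gathered}
\rd_t\bar u+\bar u\cdot\nb\bar u+\nb\bar p=\sfr,\qquad\nrm\sfr_{L^2}\le K^{-1},\\
|\nb\bar u|\lesssim N^{1/3},\qquad-\nb\bar u\,\xi\cdot\xi\le(\sigma+2)|\xi|^2,\qquad\nb\bar u(t,0)=(\sigma+O(K^{-1}))E .
\end{gathered}
\end{equation}
The residual $\sfr$ is the rescaling of $\mathsf Su^{(1)}\cdot\nb\mathsf Su^{(1)}-\mathsf S(u^{(1)}\cdot\nb u^{(1)})$. Both $\bar u$ and $\sfr$ have frequencies at most $2K^{-12}$.

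By Bernstein's inequality, $\nb\bar u$ is entire and is $O(N^{1/3})$ on $\Sigma_{K^{12}}$. Along complex trajectories in this strip, imaginary parts grow at most by the factor $e^{CN^{1/3}}$. Hence the flow $\bar\Phi$ of $\bar u$ is holomorphic on $\Sigma_{K^{11}}$. We use the labels
\[
X(t,a)=\bar\Phi(t,(a',\lambda a'')),\qquad F=\nb X,\qquad B=(\rd_tF)F^{-1}=\nb\bar u\circ X .
\]
Then $\det F=\lambda^{d-2}$, and $F,F^{-1},\rd_tF$ are slow. Since $\bar u$ has no swirl,
\[
X'=Pa',\qquad P=\exp\int_0^t\frac{\bar u_1}{x_1}(\tau,X(\tau,a))\,\ud\tau .
\]
The quotient $\bar u_1/x_1$ is an average of $\rd_1\bar u_1$ over a segment. Therefore $P^{\pm1}$, $\rd_tP$ and $Q:=P^{-2}$ are slow as well. For real $a$, the one-sided bound in \eqref{eq:ubar} gives
\begin{equation}\label{eq:Fbounds}
|F^{-1}|+P^{-1}\lesssim\mu,\qquad|F^{-T}(0,\xi'')|\lesssim\mu\lambda^{-1}|\xi''| .
\end{equation}
Slow coefficients vary by $O(K^{-8})$ over the ball $|a|\le K$. Comparing with the values at $a=0$, we have there
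\begin{equation}\label{eq:Fnear}
P^{-1}=\mu(1+O(K^{-1})),\qquad F^{-1}=\mu\diag(I_2,0)+O(\mu/\lambda).
\end{equation}

We also need
\begin{equation}\label{eq:res}
\nnrm{\sfr\circ X}_2\lesssim K^{-1}.
\end{equation}
Indeed, $|X(z)-X(a)|\lesssim K$ for $z$ in the polydisc of radius $4$ about a real point $a$. By Taylor's formula and Bernstein's inequality, the supremum of $|\sfr\circ X|$ over this polydisc has norm in $L^2_a$ at most $\sum_\alpha(CK)^{|\alpha|}\nrm{\nb^\alpha\sfr}_{L^2}/\alpha!\lesssim K^{-1}$. Cauchy's estimates now give \eqref{eq:res}.

\begin{proposition}\label{prop:column}
The solution $u^{(2)}$ with initial data $\bar u(0,x)+\nu S_0(x',x''/\lambda)$ is smooth on $[0,T]$. It satisfies the hypotheses of Lemma \ref{lem:key}, with $K$ replaced by a fixed power of $K$, and with $\log W(T)\gtrsim N^4$.
\end{proposition}

\begin{proof}
We drop the superscript, and write $M(t)=\nu\mu(t)^2$. This function is nondecreasing, with $M(0)=\nu$ and $M(T)=N^5$.

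\medskip\noindent\textit{Step 1: the equations.} We look for $u$ in the form
\begin{equation}\label{eq:ansatz}
u\circ X=\bar u\circ X+V+\nu P^{-1}S,\qquad S=\Theta Ja,\qquad V(0)=0,\quad S(0)=S_0 .
\end{equation}
Here $V$ commutes with the group generated by $O(2)$ acting on $a'$ and by the reflections of $a_3,\dots,a_d$, and the scalar $\Theta$ is invariant under this group. In the labels, the angular velocity is $\Omega=\nu Q\Theta$, and $|X'|^2\Omega=\nu|a'|^2\Theta$. Put $v=F^{-1}V$. The first equation in \eqref{eq:swirl} says that $v$ transports $|a'|^2\Theta$. By symmetry, $S\cdot\nb v=\Theta Jv=\Theta\,\frac{v\cdot(a',0)}{|a'|^2}Ja$, so this is equivalent to
\begin{equation}\label{eq:S}
\rd_tS=-v\cdot\nb S-S\cdot\nb v .
\end{equation}
The remaining equations in \eqref{eq:swirl} are \eqref{eq:linear} with $k=0$ and $h=-v\cdot\nb V+\Omega^2(X',0)-\sfr\circ X$.

The centrifugal force is almost a gradient. We have
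\[
F^T\Omega^2(X',0)=\tfrac12\Omega^2\nb(P^2|a'|^2)=\nu^2\big(Q\Theta^2(a',0)-\tfrac12|S|^2\nb Q\big).
\]
The field $\Theta^2(a',0)=-\dv(S\otimes S)$ is radial in $a'$. Hence it equals $(\nb'\Pi,0)$, where
\[
\Pi=-(\Delta')^{-1}\sum_{i,j\le2}\rd_i\rd_j(S_iS_j).
\]
The multiplier here is bounded, so $\nrm\Pi_{\cX(1)}\lesssim\nrm S_{\cX(1)}^2$. After absorbing $\nu^2\nb(Q\Pi)$ in $\sfp$, we may take
\begin{equation}\label{eq:h}
h=-v\cdot\nb V-\nu^2F^{-T}\Big(Q\,(0,\nb''\Pi)+\big(\Pi+\tfrac12|S|^2\big)\nb Q\Big)-\sfr\circ X .
\end{equation}

\medskip\noindent\textit{Step 2: existence.} We use Lemma \ref{lem:linear} with $\gamma=\sigma+2$, for which the weight is comparable to $\mu$. Put $\nrm V_*=\mu_*^2\nrm V_{\cX(\mu)}$. By \eqref{eq:slow} and \eqref{eq:Fbounds}, $\nrm v_{\cX(1)}\lesssim\nrm V_*$.

Given $(V,S)$, let $\tilde V$ solve \eqref{eq:linear} with zero data and the force \eqref{eq:h}. Then put $\tilde v=F^{-1}\tilde V$ and
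\[
\tilde S=S_0-\int_0^t(\tilde v\cdot\nb S+S\cdot\nb\tilde v)\,\ud\tau .
\]
This map preserves the symmetries. By \eqref{eq:Fbounds}, the coefficient of $\nb''\Pi$ in \eqref{eq:h} is $O(\nu^2\mu^3/\lambda)$, and we have $\nu^2\mu_*^4/\lambda=N^{-3}$. The terms with $\nb Q$ and $\sfr$ carry negative powers of $K$. Thus Lemma \ref{lem:linear}, \eqref{eq:prod}--\eqref{eq:slow} and \eqref{eq:res} give
\[
\nrm{\tilde V}_*\lesssim\nrm V_*^2+N^{-3}\big(1+\nrm S_{\cX(1)}^2\big),\qquad
\nrm{\tilde S-S_0}_{\cX(1)}\lesssim\nrm{\tilde V}_*\nrm S_{\cX(1)} .
\]
Note that $\nrm{S_0}_{\cX(1)}\lesssim1$, since $S_0$ is entire and decays rapidly on every strip. The nonlinear terms are bilinear, so the same estimates apply to differences. For a suitable $C$, the map therefore preserves the set where $\nrm V_*\le CN^{-3}$ and $\nrm{S-S_0}_{\cX(1)}\le1$, and its Lipschitz constant there is $O(N^{-3})$. Its fixed point gives a smooth solution of \eqref{eq:euler} with
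\begin{equation}\label{eq:close}
\nrm V_*+\nrm v_{\cX(1)}+\nrm{S-S_0}_{\cX(1)}\lesssim N^{-3}.
\end{equation}

\medskip\noindent\textit{Step 3: hypothesis} (i). By symmetry, the particle which starts from $(a',\lambda a'')$ has the position
\[
Z(t,a)=e^{\psi J}X(t,Y),\qquad\rd_tY=v(t,Y),\quad\rd_t\psi=\Omega(t,Y),\qquad Y(0)=a,\quad\psi(0)=0 .
\]
By \eqref{eq:close}, $Y$ is holomorphic on $\Sigma_{1/2}$, where $|Y-a|+|\nb Y-I|\lesssim N^{-3}$. We have
\[
a_1\Theta=S_2,\qquad a_2\Theta=-S_1,\qquad\Theta=\int_0^1\rd_1S_2(\tau a_1,a_2,a'')\,\ud\tau .
\]
Hence $(1+|a'|)|\Omega|\lesssim K$ on $\Sigma_1$. Cauchy's estimates give $(1+|a'|)(|\nb\psi|+|\rd_t\nb\psi|)\lesssim K$ on $\Sigma_{1/2}$. As $\psi$ is real on $\bbR^d$, it follows that $|\operatorname{Im}\psi|\le1$ on $\Sigma_{K^{-2}}$. On this last strip,
\[
\nb Z=e^{\psi J}\big(F(Y)\nb Y+P(Y)\,JY\otimes\nb\psi\big)
\]
and its time derivative are therefore bounded by $K^C$. So is its inverse, because $\det\nb Z=\lambda^{d-2}$. The flow of $u$ is $Z(t,(x',x''/\lambda))$, and (i) follows.

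\medskip\noindent\textit{Step 4: hypothesis} (ii). From \eqref{eq:ansatz},
\[
\nb u\circ X=B+(\nb V)F^{-1}+\nu\nb(P^{-1}S)F^{-1}.
\]
The first two terms are $O(N^{1/3})$. Replacing $S$ by $S_0$ in the third costs $O(\nu\mu_*^2N^{-3})=O(N^2)$. Use \eqref{eq:Fnear} for $|a|\le K$, and the decay of $S_0$ for $|a|\ge K$. We get, for all $a\in\bbR^d$,
\begin{equation}\label{eq:grad}
\nb u(t,X(t,a))=M(t)\nb'S_0(a)+O(N^2),
\end{equation}
where $\nb'S_0$ is the block $(\rd_jS_{0,i})_{i,j\le2}$, completed by zeros. The symmetric part of this block has the eigenvalues $\pm2|a'|^4e^{-|a'|^4-|a''|^2}$, whose modulus is at most $2/e$. So (ii) holds with
\[
\gamma=\frac2eM+C_1N^2
\]
for any large enough constant $C_1$. Since $\sigma\le N$, we have $M\ge e^{-2}N^5$ on $[T-1/N,T]$. Thus $\log W(T)\gtrsim N^4$.

\medskip\noindent\textit{Step 5: hypothesis} (iii). Take $a_*=e_1$. This particle stays in the plane $x''=0$. There $\nb u$ commutes with the reflections of $x_3,\dots,x_d$, so it preserves this plane and each of the remaining coordinate axes. We have $Y(t,e_1)=e_1+O(N^{-3})$. Hence $\rd_t\psi=M/e+O(N^2)$ along the trajectory, while
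\[
\nb'S_0(e_1)=\frac1e\begin{pmatrix}0&-1\\-3&0\end{pmatrix}.
\]
Write $b=e^{\psi J}(b_1e_1+b_2e_2)$. By rotational symmetry and \eqref{eq:grad}, the equation $\dot b=-\nb u(t,Z(t,e_1))b$ becomes
\[
\frac{\ud}{\ud t}\begin{pmatrix}b_1\\b_2\end{pmatrix}=\frac{2M}e\begin{pmatrix}0&1\\1&0\end{pmatrix}\begin{pmatrix}b_1\\b_2\end{pmatrix}+O(N^2)|b| .
\]
Choose $C_1$ so that the error here is at most $C_1N^2|b|$. Let $t_1$ be a time at which $2M/e=C_1N^2$, and take the solution with $b_1(t_1)=b_2(t_1)=1$. For $t\ge t_1$,
\[
\frac{\ud}{\ud t}(b_1b_2)\ge\Big(\frac{2M}e-C_1N^2\Big)|b|^2\ge2\Big(\frac{2M}e-C_1N^2\Big)b_1b_2 .
\]
For $t\le t_1$, both $\gamma$ and $|\dot b|/|b|$ are at most $2C_1N^2$. Therefore $|b(T)|/|b(0)|\ge e^{-6C_1N^2}W(T)\ge W(T)/K$. Normalizing $b(0)$ gives (iii).
\end{proof}

\begin{proposition}\label{prop:main}
For large $N$ there are smooth solutions $u_N$ on intervals $[0,T_N]$ such that, as $N\to\infty$,
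\[
T_N\to0,\qquad\nrm{u_N(0)}_\cB\to0,\qquad\int_0^{T_N}\nrm{u_N(t)}_{H^s}\,\ud t\to\infty\quad\text{for every }s>0 .
\]
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem:key} to $u^{(2)}$ with $k=\exp(N^{7/2})$, which exceeds any fixed power of $K$. Put $T_N=T\le N^{-\eta}$ and $u_N(t,x)=K^{-13}\tilde u(t,K^{13}x)$. This rescaling preserves the homogeneous $\dot B^{d/2+1}_{2,q}$ norm up to a constant, and decreases the $L^2$ norm. It turns $\bar u$ back into $\mathsf Su^{(1)}$. Since $H^{d+2}\subset B^{d/2+1}_{2,q}$, we get, for some $c>0$,
\[
\nrm{u_N(0)}_\cB\lesssim N^{-\eta}+\nu\lambda^{(d-2)/2}+K^Ck^{d+2}e^{-cN^4}\to0 .
\]
Here we used $\nu\lambda^{(d-2)/2}=N^{-8-3d/2}$. For $0<s\le1$, the rescaling changes the $H^s$ norm by a factor at most $K^C$. So \eqref{eq:key} gives
\[
\int_0^{T_N}\nrm{u_N(t)}_{H^s}\,\ud t\ge\exp\big(sN^{7/2}-CN^3\big)\to\infty .
\]
The case $s>1$ follows from the case $s=1$.
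\end{proof}

Since $H^{d/2+1}\subset B^{d/2+1}_{2,q}$ for $q\ge2$, Proposition \ref{prop:main} holds for every $1<q<\infty$. In the next two sections $q$ is any such exponent, so that Theorem \ref{thm:Besov} is proved together with the other two.

\section{Nonexistence}\label{sec:nonexist}

We use the standard weak--strong stability estimate; see \cite[\S4.4]{Lions}. Let $U\in C^1([0,T];\bigcap_nH^n)$ be divergence-free and solve the Euler equations with a force $\sfr\in L^1_tL^2$. Let $u$ be an admissible weak solution. Testing its equation with $U$ and using the energy inequality gives
\[
\tfrac12\nrm{u(t)-U(t)}_{L^2}^2\le\tfrac12\nrm{u_0-U(0)}_{L^2}^2-\int_0^t\!\!\int\big((u-U)\cdot\nb U+\sfr\big)\cdot(u-U)\,\ud x\,\ud\tau,
\]
and therefore
\begin{equation}\label{eq:ws}
\nrm{u(t)-U(t)}_{L^2}\le\big(\nrm{u_0-U(0)}_{L^2}+\nrm\sfr_{L^1_tL^2}\big)\exp\int_0^T\nrm{\nb U}_{L^\infty}\,\ud\tau .
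\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:nonexist}]
For $n\ge1$, consider the set of $u_0\in\cB$ such that every admissible weak solution on $[0,1/n]$ satisfies
\[
\int_0^{1/n}\nrm{u(t)}_{H^{1/n}}\,\ud t>n,
\]
the value $+\infty$ being allowed. Let $\mathcal O_n$ be the interior of this set, and put $\mathcal G=\bigcap_n\mathcal O_n$. Data in $\mathcal G$ clearly have the asserted property. By Baire's theorem, it suffices to show that each $\mathcal O_n$ is dense. As in \cite{BL1,BL3}, we perturb given data far away in space.

Divergence-free fields $g\in\bigcap_jH^j$ are dense in $\cB$. Fix such a $g$, its local smooth solution $u^g$, and $\varepsilon>0$. By Proposition \ref{prop:main}, we can choose $N$ so that $T_N\le1/n$, $u^g$ exists on $[0,T_N]$, $\nrm{u_N(0)}_\cB<\varepsilon$, and
\[
\int_0^{T_N}\nrm{u_N}_{H^{1/n}}\,\ud t>n+1+\int_0^{T_N}\nrm{u^g}_{H^1}\,\ud t .
\]
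For some $R\ge1$, this inequality remains true with $u_N$ replaced by its projection $\mathsf S_Ru_N$ onto the frequencies $|\xi|\le R$.

For $z\in\bbR^d$, put $U_z=u^g+u_N(\cdot-z)$. Its Lipschitz norm is bounded independently of $z$. It solves the Euler equations with the force $u^g\cdot\nb u_N(\cdot-z)+u_N(\cdot-z)\cdot\nb u^g$, which tends to zero in $L^1_tL^2$ as $|z|\to\infty$. Let $|z|$ be large, and let $u_0$ be sufficiently close to $U_z(0)$ in $L^2$. By \eqref{eq:ws}, every admissible weak solution with data $u_0$ satisfies $\nrm{u-U_z}_{L^2}\le1/(2R)$ on $[0,T_N]$. Consequently
\[
\nrm u_{H^{1/n}}\ge\nrm{\mathsf S_Ru}_{H^{1/n}}\ge\nrm{\mathsf S_Ru_N}_{H^{1/n}}-\nrm{u^g}_{H^1}-1 .
\]
Integrating in time, we see that $U_z(0)\in\mathcal O_n$. Since $\nrm{U_z(0)-g}_\cB<\varepsilon$, the set $\mathcal O_n$ is dense.

Finally, consider the Fr\'echet space $\cB\cap C^\infty(\bbR^d)$, with the norm of $\cB$ and the $C^j$ norms on balls. The fields $g$ above are dense in it, by mollification. Moreover $U_z(0)\to g$ locally in every $C^j$ as $|z|\to\infty$. So each $\mathcal O_n\cap C^\infty$ is open and dense in this space, and $\mathcal G\cap C^\infty$ is dense in it as well. In particular, $\mathcal G$ contains arbitrarily small smooth fields.
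\end{proof}

\section{Norm inflation for smooth data}\label{sec:inflation}

\begin{proof}[Proof of Theorem \ref{thm:inf}]
We may assume that $s\le1$. By Proposition \ref{prop:main}, there is $N$ with $T_N<\delta$, $\nrm{u_N(0)}_\cB<\varepsilon$ and $\int_0^{T_N}\nrm{u_N}_{H^s}\,\ud t>A$. Approximate $u_N(0)$ in $H^{d+2}$ by divergence-free fields in $C_c^\infty$. By continuous dependence on the data in $H^{d+2}$ (\cite{KL,KP}), the corresponding solutions eventually exist on $[0,T_N]$, and they converge to $u_N$ in $C([0,T_N];H^{d+2})$. They are smooth by \eqref{eq:Hn}. Any sufficiently close approximation has the required properties, with $\delta^*=T_N$.
\end{proof}

\section{Proof of the Key Lemma}\label{sec:key}

We translate $a_*$ to the origin and replace $u$ by $K^{11}u(t,K^{-11}x)$. This preserves (ii) and (iii), and changes the norms in \eqref{eq:key} by factors at most $K^C$. We may therefore assume that $F,F^{-1},\rd_tF$ are slow and that $a_*=0$. Let $k\ge1$ and $\cD=\nb+ke_d\rd_\theta$.

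\medskip\noindent\textit{Step 1: the equation for the profile.} The unknown is a field $v(t,a,\theta)$ with $\cD\cdot v=0$. Let $\langle v\rangle$ be its average in $\theta$, and $w=v-\langle v\rangle$. The constraint splits into
\begin{equation}\label{eq:split}
\dv\langle v\rangle=0,\qquad kw_d=-\rd_\theta^{-1}\dv w,
\end{equation}
where $\rd_\theta^{-1}$ denotes the primitive with mean zero. Define $\zeta(t,a)$ by
\begin{equation}\label{eq:zeta}
\rd_t\zeta=(I+\nb\zeta)\langle v\rangle,\qquad\zeta(0)=0,
\end{equation}
and put
\[
Y=a+\zeta,\qquad Z=X(t,Y),\qquad G=\nb Z=F(Y)(I+\nb\zeta).
\]
Since $\rd_tY=\langle v\rangle\cdot\nb Y$, the map $Y$ is the inverse of the flow of $-\langle v\rangle$. Thus $Y$ and $Z$ are volume-preserving diffeomorphisms. Moreover,
\begin{equation}\label{eq:Zt}
\rd_tZ=u(Z)+G\langle v\rangle,\qquad\rd_tG=B(Y)G+\nb(G\langle v\rangle).
\end{equation}
We define $\tilde u$ by
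\begin{equation}\label{eq:utilde}
\tilde u(t,Z(t,a))=u(t,Z(t,a))+G(t,a)\,v(t,a,ka_d).
\end{equation}
This field is divergence-free, and $\tilde u(Z)=\rd_tZ+Gw$. If $\bbP\sfp=0$, then $\sfp(t,a,ka_d)$ is curl-free, and hence a gradient. Subtracting the equation for $u$, we see that $\tilde u$ solves the Euler equations provided that
\[
\rd_t(Gv)+(w\cdot\cD)(Gv)+B(Y)Gv+G^{-T}\sfp=0,\qquad\bbP\sfp=0 .
\]
Multiply by $G^T$, and use \eqref{eq:split} and \eqref{eq:Zt}. The result is \eqref{eq:linear2}, that is, \eqref{eq:linear} for $V=Fv$, with $h=F^{-T}\mathcal N(v)$ and
\begin{equation}\label{eq:N}
\begin{aligned}
\mathcal N(v)={}&(F^TF-G^TG)\rd_tv+2\big(F^TBF-G^TB(Y)G\big)v\\
&-G^T\Big[(v\cdot\nb)(G\langle v\rangle)+(w\cdot\nb)(Gv)-(\rd_\theta^{-1}\dv w)\,G\,\rd_\theta v\Big].
\end{aligned}
\end{equation}
The frequency $k$ does not appear in \eqref{eq:N}. The term $k\langle v_d\rangle\rd_\theta v$ has been removed by the choice of coordinates, and $kw_d\rd_\theta v$ has been rewritten by \eqref{eq:split}.

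\medskip\noindent\textit{Step 2: existence.} Put $\widehat W=W/W(T)\le1$ and
\[
\nrm v=\nrm v_{\cX(\widehat W)}+\nrm{\rd_tv}_{\cY(\widehat W)},
\]
so that $\nrm v_{\cX(1)}\le\nrm v$. By \eqref{eq:prod} and \eqref{eq:gain}, the operator $\zeta\mapsto\int_0^t\nb\zeta\,\langle v\rangle$ has norm $O(\nrm v)$ with respect to $\nrm\zeta_{\cX(1)}+\nrm{\nb\zeta}_{\cX(1)}$. The function $\int_0^t\langle v\rangle$ has size $O(\nrm v)$ in the same norm. For small $\nrm v$, equation \eqref{eq:zeta} is therefore solved by a Neumann series.

For $c=F$ or $c=B$, we expand
\[
c(Y)-c=\sum_{\alpha\ne0}\frac{\nb^\alpha c}{\alpha!}\,\zeta^\alpha .
\]
By Cauchy's estimates, multiplication by $\nb^\alpha c/\alpha!$ has norm $O(K^2)$ on the algebra $\cX(1)$, uniformly in $\alpha$. So the series converges in $\cX(1)$. It follows that $G-F$ and $B(Y)-B$ are Lipschitz functions of $v$ with values in $\cX(1)$, with constant $K^C$, on the ball $\nrm v\le K^{-C}$. They vanish at $v=0$.

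Every term of \eqref{eq:N} is thus at least quadratic, and is covered by \eqref{eq:prod} and \eqref{eq:slow}. For the last term, we use the bound on $\rd f\,\rd g$ in \eqref{eq:prod} with $f=\rd_\theta^{-1}w$ and $g=v$. We conclude that $\mathcal N(0)=0$ and
\begin{equation}\label{eq:Nlip}
\nrm{\mathcal N(v)-\mathcal N(\hat v)}_{\cY(\widehat W)}\le K^C(\nrm v+\nrm{\hat v})\nrm{v-\hat v}\qquad\text{if }\nrm v,\nrm{\hat v}\le K^{-C}.
\end{equation}

As initial data we take $v(0)=\delta\,W(T)^{-1}v^0$, where $0<\delta<1$ and
\[
v^0=\frac1k\Big[b(0)\,\cD_d-e_d\,(b(0)\cdot\cD)\Big]\big(e^{-|a|^2}\sin\theta\big).
\]
Then $\cD\cdot v^0=0$. Since $b(0)\perp e_d$, we also have $\nnrm{v^0}_2\lesssim1$ uniformly in $k$. By Lemma \ref{lem:linear}, the solution of \eqref{eq:linear2} with these data and a given force $h$ satisfies $\nrm v\le K^C(\delta+\nrm h_{\cY(\widehat W)})$. Together with \eqref{eq:Nlip}, the contraction principle yields a solution of the nonlinear problem whenever $\delta\le K^{-C}$. It obeys
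\begin{equation}\label{eq:sol}
\nrm v+\nrm\sfp_{\cY(\widehat W)}+\nrm{G-F}_{\cX(1)}\le K^C\delta,\qquad\nrm h_{\cY(\widehat W)}\le K^C\delta^2,
\end{equation}
with $C$ independent of $k$ and $\delta$. Formula \eqref{eq:utilde} now defines a smooth solution on $[0,T]$. We have $\tilde u(0,x)-u(0,x)=\delta\,W(T)^{-1}v^0(x,kx_d)$, which gives the first inequality in \eqref{eq:key}.

\medskip\noindent\textit{Step 3: the amplitude of the wave.} Let $c(t)$ be the projection onto $e_d^\perp$ of
\[
\frac1\pi\int_0^{2\pi}V(t,0,\theta)\cos\theta\,\ud\theta .
\]
Then $c(0)=\delta\,b(0)/W(T)$. For $j<d$, the relation $\cD_d\sfp_j=\cD_j\sfp_d$ reads $k\rd_\theta\sfp_j=\rd_j\sfp_d-\rd_d\sfp_j$. Integrating by parts in $\theta$, we see that the cosine coefficient of $\sfp_j$ is $O(k^{-1}\nnrm\sfp_1)$. By (iii), both $B(t,0)$ and $F(t,0)$ preserve $e_d^\perp$ and $\bbR e_d$. Hence \eqref{eq:linear} gives
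\[
|\dot c+B(t,0)c|\lesssim\nnrm h_1+Kk^{-1}\nnrm\sfp_1 .
\]
By (ii), the propagator of $\dot c=-B(t,0)c$ from time $\tau$ to a later time $t$ has norm at most $W(t)/W(\tau)\le1/\widehat W(\tau)$. Duhamel's formula and \eqref{eq:sol} yield
\[
\Big|c(t)-\frac{\delta\,b(t)}{W(T)}\Big|\le K^C\Big(\delta^2+\frac\delta k\Big).
\]
Since $|B|\le K^2$, hypothesis (iii) implies $|b(t)|\ge W(T)/(eK)$ on the interval $I=[T-K^{-2},T]$. Also $|Gv-V|\le K^C\delta^2$ by \eqref{eq:sol}. We now fix $\delta=K^{-C_2}$, with $C_2=C_2(d)$ large, and require $k\ge K^{C_2}$. Then
\begin{equation}\label{eq:amp}
\Big|\frac1\pi\int_0^{2\pi}(Gv)(t,0,\theta)\cos\theta\,\ud\theta\Big|\ge\frac\delta{4K}\qquad(t\in I).
\end{equation}

\medskip\noindent\textit{Step 4: the Sobolev norm.} Fix $t\in I$, and put $\mathcal U(a,\theta)=u(t,Z(t,a))+(Gv)(t,a,\theta)$. This function is Lipschitz on $\mathbb M$ with constant $K^C$. Its first term does not depend on $\theta$. By \eqref{eq:amp}, there is therefore $\theta_*$ with $|\mathcal U(0,\theta_*+\pi)-\mathcal U(0,\theta_*)|\ge\delta/(4K)$.

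Let $\mathcal V(a)=\tilde u(t,Z(t,a))=\mathcal U(a,ka_d)$. Take $C_3=C_3(d)$ large and $k\ge K^{2C_3}$. Then
\[
|\mathcal V(a+\pi e_d/k)-\mathcal V(a)|\ge\frac\delta{8K}
\]
whenever $|a|\le K^{-C_3}$ and $ka_d$ lies within $K^{-C_3}$ of $\theta_*+2\pi\mathbb Z$. These points form a set of measure at least $K^{-C}$. For $0\le s\le1$, Plancherel's theorem gives
\[
K^{-C}\le\nrm{\mathcal V(\cdot+\pi e_d/k)-\mathcal V}_{L^2}\lesssim k^{-s}\nrm{\mathcal V}_{H^s}.
\]
The map $Z$ preserves volume and has Lipschitz constant at most $K^C$. Interpolating between $L^2$ and $H^1$, we get $\nrm{\mathcal V}_{H^s}\le K^C\nrm{\tilde u(t)}_{H^s}$. Thus $\nrm{\tilde u(t)}_{H^s}\ge K^{-C}k^s$ for all $t\in I$. Integration over $I$ gives the second inequality in \eqref{eq:key}. \qed

\end{document}
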